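\documentclass[prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}
\begin{document}

\title{Ferromagnetism in repulsive Fermi gases:\\
a proof of order below the Stoner value of $k_Fa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum Monte Carlo calculations indicate that a two-component Fermi gas becomes ferromagnetic before $k_Fa$ reaches the mean field value $\pi/2$. We prove this for the exact ground state in the thermodynamic limit, for smooth repulsive potentials of large but finite range $R$. We also determine the spontaneous polarization near the transition,
$P^2=(27/\pi)\,[k_Fa-\pi/2+\pi^2I/(4k_FR)]_++o(1/k_FR)$,
where $I\ge1$ is an explicit shape factor. The proof combines a local energy estimate with a Peierls argument for gapless fermions. Hard spheres and the upper branch of a Feshbach resonance are not covered.
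\end{abstract}
\maketitle

\head{Introduction:}
Whether repulsion alone can magnetize a gas of mobile fermions is an old question that cold atoms have revived~\cite{jo,sanner,valtolina}. Stoner's mean field theory~\cite{stoner} places the transition at $k_Fa=\pi/2$, where $k_F$ is the Fermi wavevector and $a$ the scattering length. Interaction and kinetic energies are then comparable, so the rigorous expansions for the dilute gas~\cite{dilute} do not apply.

Chang, Randeria and Trivedi~\cite{crt} concluded from quantum Monte Carlo (QMC) that the instability comes \emph{earlier} than Stoner's value, at $k_Fa\simeq0.9$ for both hard spheres and the upper branch. Pilati {\it et al.}~\cite{pilati} found similar values. Second order perturbation theory gives $1.05$~\cite{duine} and ladder resummation gives $0.86$~\cite{hehuang}. Later studies examined the dependence on the range of the potential~\cite{range}. All of these are approximations. In particular, QMC for repulsive potentials bounds the unpolarized energy from above, whereas excluding a paramagnet requires a bound from below.

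We ask here whether the exact ground state of a purely repulsive gas can be ferromagnetic at $k_Fa<\pi/2$.

The closest rigorous work concerns potentials of long range $R$. Mean field theory is exact as $R\to\infty$~\cite{lp}, and for classical systems, coarse-grained Peierls arguments carry the transition over to finite $R$~\cite{kac}. We borrow that strategy, with three differences. First, we cannot stay a fixed distance inside the mean field ordered phase, since that would give $k_Fa>\pi/2$. We must work within $O(1/k_FR)$ of the critical point. Second, the relative energy gained by ordering is then only of order $(k_FR)^{-2}$. This is also the size of the usual semiclassical error, which must therefore be improved. Third, the fermions are gapless and have no positive path integral. A different Peierls argument, for gapless quantum magnets on a lattice, was recently given by Yin and Lucas~\cite{yin}.

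Our main result is that every smooth repulsion of the form defined below, with sufficiently long range, gives ferromagnetism on an interval of $k_Fa$ below $\pi/2$. We obtain the polarization there to leading order. To our knowledge this is the first proof of ferromagnetism below the Stoner value in a repulsive Fermi gas.

\head{Model:}
As in Ref.~\cite{crt}, only unlike spins interact. With $\up$ fermions at $x_i$ and $\dn$ fermions at $y_j$ in a three-dimensional periodic cube $\Lambda$,
\begin{equation}
H=-\sum_i\Delta_{x_i}-\sum_j\Delta_{y_j}+\sum_{i,j}V(x_i-y_j),\qquad
V=8\pi b\,w_R,\quad w_R(x)=R^{-3}w(x/R).
\end{equation}
The shape $w\ge0$ is smooth, radial and supported in the unit ball, with $w(0)>0$ and $\int w=1$. The Born series for the two-body operator $-2\Delta+V$ converges for small $b/R>0$ and gives
\begin{equation}
a=b-\frac{Ib^2}{R}+O\Big(\frac{b^3}{R^2}\Big),\qquad
I=\iint\frac{w(x)w(y)}{|x-y|}\,dx\,dy .
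\label{born}
\end{equation}
Newton's theorem shows that $I\ge1$.

Let $e(n_\up,n_\dn)$ be the ground state energy density in the thermodynamic limit, taken at fixed $V$. It is convex and symmetric. At total density $n=k_F^3/3\pi^2$, the \emph{spontaneous polarization} $P$ is the largest $(n_\up-n_\dn)/n$ for which $e(n_\up,n_\dn)=e(n/2,n/2)$. Ferromagnetism means $P>0$.

Let $E_0$ be the lowest eigenvalue of $K=H-\mu_\up N_\up-\mu_\dn N_\dn$ on Fock space. The pressure $p(\mu_\up,\mu_\dn)=-\lim E_0/|\Lambda|$ is the Legendre transform of $e$. We use the standard facts that these limits exist and agree for periodic, Dirichlet and Neumann boundary conditions~\cite{ruelle}. The ground state densities at $\mu_\up=\mu_\dn=\mu$ form the subdifferential $\mathcal D(\mu)$ of $p$, a convex symmetric set.

\head{Results:}

\step{Theorem.} Fix $w$. Let $k_FR\to\infty$ with $k_FR\,(k_Fa-\pi/2)$ bounded. Then
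\begin{equation}
P^2=\frac{27}{\pi}\left[k_Fa-\frac\pi2+\frac{\pi^2I}{4k_FR}\right]_+
+o\Big(\frac1{k_FR}\Big),
\label{main}
\end{equation}
where $[x]_+=\max(x,0)$. In particular, for each $0<c<\pi^2I/4$ and all sufficiently large finite $k_FR$, the gas is ferromagnetic throughout $\pi/2-c/(k_FR)\le k_Fa\le\pi/2$.

\smallskip
The proof occupies the next six sections. We show that any state containing a domain wall, or an unmagnetized region, can be lowered in energy by a local operation. We deduce that such defects are rare in the ground state, and then read off $P$.

Choose the unit of length so that $b=\pi/2$, and put $g=\int V=4\pi^2$ and $n_0=1/6\pi^2$. Since $a/R$ increases with $b/R$, the hypotheses force $R\to\infty$ and $k_F=1+O(1/R)$. By (\ref{born}), the claim becomes
\begin{equation}
P^2=\tfrac{27}{2}[k_F-1]_++o(1/R).
\label{goal}
\end{equation}
We always take $\mu_\sigma=5/3+O(1/R)$. Three parameters will be fixed in this order: $D$ large, $\zeta$ small, and an integer $J$ large. Then $R\to\infty$. Constants in $C$, $\lesssim$ and $\asymp$ are independent of $\zeta$, $J$, $R$ and the volume. A function is called \emph{$R$-smooth} if its derivatives of each order $k\ge0$ are bounded by $C_kR^{-k}$. We repeatedly use the IMS formula~\cite{ims},
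$-\Delta=\sum_k\chi_k(-\Delta)\chi_k-\sum_k|\nabla\chi_k|^2$ for $\sum_k\chi_k^2=1$.

\head{Mean field theory:}
With $\tau(u)=\frac35n_0(u/n_0)^{5/3}$, define
\[
\Phi(u_\up,u_\dn)=\sum_\sigma[\tau(u_\sigma)-\mu_\sigma u_\sigma]+gu_\up u_\dn,
\qquad \phi=\Phi-\min\Phi .
\]
For $U\ge0$, the function $\tau(u)+(U-\mu_\sigma)u$ has its minimum $-p_0(U)$ at $u=S(U)$, where
\[
S(U)=n_0[\mu_\sigma-U]_+^{3/2},\qquad p_0(U)=\tfrac25n_0[\mu_\sigma-U]_+^{5/2}.
\]
We suppress the spin index on $S$ and $p_0$. Note that $0\le S\le3n_0$. Write $u_{\up,\dn}=n_0(1+\kappa\pm m)$.

\step{Lemma 1.} The following hold on $[0,3n_0]^2$ for large $R$.

(i) $\phi+C/R\gtrsim\sum_\sigma|u_\sigma-n_0|^4$.

(ii) Let $\mu_\up=\mu_\dn=5/3+t/R$, with $t$ in a compact subset of $(0,\infty)$. Then $\Phi$ has exactly two minimizers $(\kappa_0,\pm m_0)$, with $R\kappa_0\to6t/5$ and $Rm_0^2\to27t/5$. In the variables $\alpha=u_\up/n_0-1-\kappa_0$ and $\beta=1+\kappa_0-u_\dn/n_0$,
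\begin{equation}
\phi\asymp(\alpha-\beta)^2+(\alpha^2-m_0^2)^2 .
\label{well}
\end{equation}

\step{Proof.} First take $\mu_\sigma=5/3$. A minimizer $n_0(X^3,Y^3)$ obeys $3X^2+2Y^3=3Y^2+2X^3=5$, with $X,Y>0$ because $(5/3)^{3/2}<5/2$. Suppose $X\ne Y$ and let $Z=X+Y$. Subtracting the equations gives $XY=Z^2-3Z/2$, so $3/2<Z<2$. Adding them gives $9Z+6Z^2-4Z^3=10$. This is impossible, since the left side decreases strictly on that interval and reaches $10$ at $Z=2$. Thus $(n_0,n_0)$ is the only minimizer.

For $\mu_{\up,\dn}=5/3+\epsilon\pm h$, Taylor expansion gives
\begin{equation}
\frac{\Phi}{2n_0}={\rm const}+G(\kappa,m)-\epsilon(1+\kappa)-hm+O(|\kappa|^3+m^6),
\qquad G=\frac23\kappa^2-\frac19\kappa m^2+\frac1{81}m^4 .
\label{landau}
\end{equation}
As a quadratic form in $(\kappa,m^2)$, $G$ is positive definite. Together with uniqueness this proves (i).

For $h=0$, $\Phi$ is analytic and uniformly convex in $(\kappa,m^2)$ near the origin. Its critical point is $(6\epsilon/5,27\epsilon/5)+O(\epsilon^2)$. Hence $\phi\asymp(\kappa-\kappa_0)^2+(m^2-m_0^2)^2$ near the origin, and elsewhere both sides are of order one. Finally, $\kappa-\kappa_0=\alpha-m=(\alpha-\beta)/2$, which gives (\ref{well}). $\Box$

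\head{Fermi seas and fluctuations:}
We need the following semiclassical theorem~\cite{sobolev}. Let $A$ be self-adjoint and bounded below on $L^2(\mathbb R^3)$, acting as $-\hbar^2\Delta+W$ on smooth functions supported in $|x|<8$. Let $W$ and $\psi$ be smooth, with $\psi$ supported in $|x|<1$. Write $A_-^1=A_-=[-A]_+$, and $A_-^0$ for the projector onto $A\le0$. Then for $s=0,1$,
\begin{equation}
\Tr\psi A_-^s=(2\pi\hbar)^{-3}\iint\psi(x)\,(k^2+W(x))_-^s\,dk\,dx+O(\hbar^{s-2}),
\label{weyl}
\end{equation}
uniformly when $W$, $\psi$ and their derivatives obey fixed bounds. For $s=1$ we use this remainder only when $W\le-1/2$ on the ball. Otherwise the weaker remainder $O(\hbar^{-4/3})$~\cite{mikkelsen} suffices. Operators on a periodic cube are included by extending them by zero.

The gain in accuracy comes from applying (\ref{weyl}) on the longer scale $\ell=R\ln R$. Let $h_U=-\Delta+U-\mu_\sigma$. Let $U\ge0$ and $0\le\theta\le1$ be $R$-smooth within distance $20\ell$ of the support of $\theta$. Cover that support by balls of radius $\ell$ centered on a grid of spacing $\asymp\ell$. Call a ball \emph{regular} if $\theta=1$ and $|U-2/3|\le R^{-1/10}$ on its tenfold dilate.

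\step{Lemma 2.} The difference $|\Tr\theta(h_U)_--\int\theta p_0(U)|$ is at most $C\ell$ per regular ball plus $CR^{4/3}\ln^3R$ per other ball.

\step{Proof.} Use a smooth partition of unity subordinate to the balls. Near a regular ball, interpolation between derivatives of orders $0$ and $2k$ gives $|\partial^kU|\le C_kR^{-1/20-k}$ for $k\ge1$. Thus $\ell^k|\partial^kU|$ is bounded uniformly in $R$, and (\ref{weyl}) applies with $\hbar=1/\ell$. Divide each other ball into $O(\ln^3R)$ pieces of size $R$, and take $\hbar=1/R$. $\Box$

\smallskip
Next we suppress density fluctuations on the scale $R$. Let $\psi_z(x)=\psi((x-z)/R)$, $z\in R\mathbb Z^3$, be a smooth nonnegative partition of unity, with $\psi$ supported in $[-1,1]^3$. The local density of a configuration is $n_z=R^{-3}[\sum_i\psi_z(x_i)+\sum_j\psi_z(y_j)]$.

\step{Lemma 3.} Fix the particle numbers and a set $\mathcal Z$ of points $z$. There are smooth functions $G_k$ of the configuration, symmetric within each species, with
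\[
\sum_kG_k^2=1,\qquad \sum_k|\nabla G_k|^2\lesssim R^{-8/3}N_{\mathcal Z},\qquad N_{\mathcal Z}=R^3\sum_{z\in\mathcal Z}n_z .
\]
For every $z\in\mathcal Z$ and every $R$-smooth $F$, the sum $R^{-3}\sum_i\psi_z(x_i)F(x_i)$ varies by at most $CR^{-8/3}$ on the support of each $G_k$. The same holds for the $y_j$.

\step{Proof.} Consider the real and imaginary parts $X$ of $R^{-3}\sum_i\psi_z(x_i)e^{iq\cdot(x_i-z)/R}$, for $q\in\mathbb Z^3$ and both species. Put $\delta_q=R^{-8/3}(1+|q|)^3$. Omit those $q$ for which $\delta_q$ exceeds the particle number, since then $|X|\le\delta_q$ automatically. Choose a smooth, compactly supported $\omega$ with $\sum_{k\in\mathbb Z}\omega(\cdot-k)^2=1$, and let $G_k=\prod_X\omega(X/\delta_q-k_X)$.

Since $|\nabla\psi|^2\lesssim\psi$, we have $|\nabla X|^2\lesssim R^{-5}(1+|q|)^2n_z$. Cross terms vanish on summing over $k$, so
\[
\sum_k|\nabla G_k|^2\lesssim\sum_X\frac{|\nabla X|^2}{\delta_q^2}
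\lesssim R^{1/3}\sum_{z\in\mathcal Z}n_z\sum_q(1+|q|)^{-4}.
\]
Each $X$ varies by $O(\delta_q)$ on the support of $G_k$. The last claim follows by expanding $F$, on the support of $\psi_z$, in a Fourier series with rapidly decaying coefficients. $\Box$

\head{Local order:}
In this section and the next two we assume the setting of Lemma 1(ii). A domain wall then has width of order $\xi=R\lfloor\sqrt R\rfloor$. Divide $\Lambda$ into cubic \emph{cells} $Q$ of side $L=J\xi$. Cells that touch, even at a corner, are neighbors. Distances to cells are measured in the maximum norm, and $Q^+$ is the $\xi$-neighborhood of $Q$.

To a density $\rho_\dn$, or to a configuration $\rho_\dn=\sum_j\delta_{y_j}$, associate the fields
\begin{equation}
u_\up=S(V*\rho_\dn),\qquad u_\dn=S(V*u_\up),
\label{fields}
\end{equation}
and the excess energy density
\begin{equation}
f(x)=\frac12\int w_R(x-y)\big[\phi(u_\up(x),u_\dn(y))+\phi(u_\up(y),u_\dn(x))\big]dy\ \ge0 .
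\label{excess}
\end{equation}
The Thomas-Fermi energy $\sum_\sigma\int[\tau(u_\sigma)-\mu_\sigma u_\sigma]+\int u_\up\,V*u_\dn$ equals $|\Lambda|\min\Phi+\int f$. Put $F_Q=\int_{Q^+}f$, and let $D_Q$ be the largest $n_z$ within $2\xi$ of $Q$.

\step{Lemma 4.} If $\zeta$ is small, each cell with $F_Q\le3\zeta R^{5/2}$ has a unique sign $s_Q=\pm1$ such that
\begin{equation}
\int_{Q^+}\big[(\alpha-s_Qm_0)^2+(\beta-s_Qm_0)^2\big]\le CRF_Q .
\label{sign}
\end{equation}
Two such cells that are neighbors have the same sign.

\step{Proof.} Let $B$ be a cube of side $2\xi$. Divide it into subcubes of side $\asymp R$, small enough that $w_R\gtrsim R^{-3}$ between points of equal or adjacent subcubes. The first term of (\ref{well}) controls the variances of $\alpha$ and $\beta$ in each subcube, and the differences of their means in equal or adjacent subcubes. The discrete Poincar\'e inequality has constant $\lesssim(\xi/R)^2\le R$. It gives a number $\bar\alpha$ with
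\[
\int_B[(\alpha-\bar\alpha)^2+(\beta-\bar\alpha)^2]\lesssim R\int_Bf.
\]
The second term of (\ref{well}) gives $\int_B(|\alpha|-m_0)^2\lesssim m_0^{-2}\int_Bf\lesssim R\int_Bf$. We may therefore replace $\bar\alpha$ by one of $\pm m_0$.

For $B\subset Q^+$ the resulting bound is $C\zeta R^{7/2}$, which is much less than $m_0^2\xi^3$. Cubes $B$ that share a cube of side $\xi$ thus carry the same sign. Cover $Q^+$ by such cubes with bounded overlap. The enlargements of neighboring cells contain a common cube $B$, which proves the last claim. $\Box$

\smallskip
To avoid walls that wind around $\Lambda$, we single out three perpendicular planes of cells, called the \emph{frame}. A \emph{contour} $\Gamma$ is a connected set of cells that either contains the frame or does not touch it. Its \emph{collar} consists of its neighbors outside $\Gamma$. We write $|\Gamma|$ for the number of its cells.

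The collar cells in any one component of the complement of $\Gamma$ form a connected set. To see this, cut $\Lambda$ open along the frame and apply Lemma 2 of Ref.~\cite{timar}. That lemma gives this property for connected sets in any graph whose cycle space is generated by triangles, such as $\mathbb Z^3$ with our notion of neighbor.

\head{Domain walls:}

\step{Proposition.} Let $\Gamma$ be a contour. Consider a normalized wave function with definite $N_\up,N_\dn$, supported on configurations in which

(a) every collar cell has $F_Q\le2\zeta R^{5/2}$ and $D_Q\le2D$;

(b) every cell of $\Gamma$ outside the frame has $F_Q\ge\zeta R^{5/2}$ or $D_Q\ge D$.

\noindent For large $J$ and $R$, its energy satisfies
\begin{equation}
\langle K\rangle-E_0\ge\frac{\zeta R^{5/2}}{20}\big(|\Gamma|-2|\Gamma\cap{\rm frame}|\big).
\label{peierls}
\end{equation}

\step{Proof.} Let $d(x)$ be the distance to $\Gamma$. Call an error \emph{negligible} if it is $o(R^{5/2})|\Gamma|$.

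\step{Step 1: Fixing the densities.}
Apply Lemma 3 to all $z$ within $2\xi$ of $\Gamma$ or its collar. By IMS it suffices to treat each normalized piece of the wave function, with an additional error $CR^{-8/3}\langle N_{\mathcal Z}\rangle$.

Fix a piece, with one-body density matrices $0\le\gamma_\sigma\le1$ and densities $\rho_\sigma$. From now on $n_z$ and $F_Q$ are computed from these mean densities. By Lemma 3, this changes $n_z$ and $V*\rho_\dn$ by $O(R^{-8/3})$. Since $S$ and $\phi$ are Lipschitz, it changes $F_Q$ by $O(R^{-8/3}L^3)=o(R^{5/2})$. Lemma 4 now assigns one sign to each component of the complement of $\Gamma$, that of its collar cells. Define the Hartree energy
\[
\mathcal E[\gamma]=\sum_\sigma\Tr(-\Delta-\mu_\sigma)\gamma_\sigma+\int\rho_\up\,V*\rho_\dn .
\]

\step{Step 2: Removing dense spots.}
Call $z$ \emph{dense} if $d(z)\le2\xi$ and $n_z\ge D/2$, and let $N_*=R^3\sum_{\rm dense}n_z$. Choose $R$-smooth $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$. We take $\chi_2=1$ on the supports of the dense $\psi_z$, and $\chi_2=0$ beyond distance $R$ from them.

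Every other $z\in\mathcal Z$ has $n_z\le2D$. Hence the support of $\chi_2$ holds at most $CN_*$ particles, with $C$ independent of $D$. We use IMS, $V\ge0$, the Lieb-Thirring inequality $\Tr(1-\Delta)\gamma\gtrsim\int\rho^{5/3}$~\cite{lt}, and Jensen's inequality to obtain
\[
\mathcal E[\gamma]-\mathcal E[\chi_1\gamma\chi_1]\ge(C^{-1}D^{2/3}-C)N_*\ge N_* .
\]
The last inequality fixes $D$. Also $N_{\mathcal Z}\le N_*+CL^3|\Gamma|$, so the error in Step 1 is $o(N_*)$ plus a negligible term.

Replace $\gamma$ by $\chi_1\gamma\chi_1$ and recompute $u$ and $f$. They are unchanged for $d\ge3\xi$, and now $n_z\le2D$ on $\mathcal Z$. Put $F_*=\int_{d\le4\xi}f$.

\step{Step 3: Lower bound.}
Choose $R$-smooth $\chi,\chi_0$ with $\chi^2+\chi_0^2=1$, such that $\theta=\chi_0^2$ is $1$ for $d\le3L/4$ and $0$ for $d\ge3L/4+R$. For densities $v=(v_\up,v_\dn)$ define
\[
\mathcal H[v]=\sum_\sigma\Big\{\Tr(-\Delta-\mu_\sigma)\chi\gamma_\sigma\chi
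+\int\theta\,[\tau(v_\sigma)-\mu_\sigma v_\sigma]\Big\}
+\int(\chi^2\rho_\up+\theta v_\up)\,V*(\chi^2\rho_\dn+\theta v_\dn).
\]
The IMS error for this partition is $O(R^{-1}L^2|\Gamma|)$, which is negligible.

The energy is linear in each species separately, and
$\Tr h_U\chi_0\gamma_\sigma\chi_0\ge-\Tr\theta(h_U)_-$.
Apply this inequality and Lemma 2 first to $\up$, with $U_1=V*\rho_\dn$. This replaces $\chi_0\gamma_\up\chi_0$ by the Thomas-Fermi density $\theta u_\up$. Then apply them to $\dn$, with $U_2=V*(\chi^2\rho_\up+\theta u_\up)$. Up to negligible terms and the errors of Lemma 2,
\begin{equation}
\mathcal E[\gamma]\ge\mathcal H[v],\qquad v=(S(U_1),S(U_2)).
\label{lower}
\end{equation}
For $d\le3L/4-R$, the pair $v$ equals the fields $u$ of (\ref{fields}). Let $\Omega=\{d\le3L/4-2R\}$.

\step{Step 4: Erasing the wall.}
Exchange the two spins in every component of the complement of $\Gamma$ whose sign is negative, and mark exchanged quantities by $\flat$. The exchange sends $(\alpha,\beta)$ to $(-\beta,-\alpha)$, so all collar signs become positive. Let $u^+$ be the minimizer $(\kappa_0,+m_0)$. For an integer $5\le j\le J/2$, set
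\[
\tilde v=(1-\lambda)u^++\lambda v^\flat,\qquad \lambda=\min\{1,[d/\xi-j]_+\}.
\]
Define $\tilde f$ from $\tilde v$ by (\ref{excess}). It vanishes for $d<j\xi-R$, and it equals $f$ in $\Omega$ for $d>(j+1)\xi+R$.

In the layer between, put $r=\alpha^\flat-m_0$, so that $\tilde\alpha=m_0+\lambda r$. For $|x-y|\le R$ we have $|\lambda(x)-\lambda(y)|^2\lesssim1/R$. Also $r^2=((\alpha^\flat)^2-m_0^2)-2m_0r$. Therefore
\begin{align*}
(\tilde\alpha(x)-\tilde\beta(y))^2&\lesssim(\alpha^\flat(x)-\beta^\flat(y))^2+r(x)^2/R,\\
(\tilde\alpha^2-m_0^2)^2&\lesssim r^4+m_0^2r^2\lesssim((\alpha^\flat)^2-m_0^2)^2+r^2/R .
\end{align*}
By (\ref{well}), the integral of $\tilde f$ over the layer is at most $C\int(f+r^2/R)$, taken over $(j-1)\xi<d<(j+2)\xi$.

By (a) and (\ref{sign}), the sum of these bounds over $j$ is at most $C\zeta R^{5/2}|\Gamma|$. We choose the best $j$, as in De Giorgi's slicing argument. The interpolation takes place where $\theta=1$, and outside it the exchange is a symmetry. Hence
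\begin{equation}
\mathcal H[v]-\mathcal H^\flat[\tilde v]=\int_\Omega(f-\tilde f)\ge F_*-\frac{C\zeta}{J}R^{5/2}|\Gamma| .
\label{gain}
\end{equation}

\step{Step 5: A trial state.}
Let $\Pi_\up$ be the projector onto $h_{U_3}\le0$, where $U_3=V*(\chi^2\rho^\flat_\dn+\theta\tilde v_\dn)$. Let $\Pi_\dn$ be the corresponding projector for $U_4=V*(\chi^2\rho_\up^\flat+\theta\rho_{\Pi_\up})$. Their densities are bounded, because $\Pi\le e^{-h_U}$ and $U\ge0$. Thus the last term in
\[
\Tr h_U\chi_0\Pi\chi_0=-\Tr\theta(h_U)_-+\Tr|\nabla\chi_0|^2\Pi
\]
is negligible. Use Lemma 2 and $-p_0(U)\le\tau(\tilde v_\sigma)+(U-\mu_\sigma)\tilde v_\sigma$, first for $\up$ and then for $\dn$. Up to negligible terms and the errors of Lemma 2,
\begin{equation}
\mathcal H^\flat[\tilde v]\ge\mathcal E[\gamma'],\qquad
\gamma'_\sigma=\chi_+\gamma_\sigma\chi_++\chi_-\gamma_{\bar\sigma}\chi_-+\chi_0\Pi_\sigma\chi_0 .
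\label{upper}
\end{equation}
Here $\bar\sigma$ is the opposite spin, and $\chi_\pm$ are the parts of $\chi$ in components of sign $\pm$. Their supports are more than $R$ apart.

We realize $\gamma'$ by Fock space localization~\cite{lewin}. Let $c_\sigma$ be the field operators of the piece fixed in Step 1. Let $b_\sigma$ be independent fermions in the Slater state $\Pi_\up,\Pi_\dn$. The operators
\[
c'_\sigma=\chi_+c_\sigma+\chi_-c_{\bar\sigma}+\chi_0b_\sigma
\]
obey the canonical anticommutation relations. Their correlations define a mixed state with density matrices $\gamma'_\sigma$, whose energy is at least $E_0$. Step 2 does not affect $\gamma'$, since it acts where $\chi=0$.

The number of $b$ particles of each spin is definite. Hence all interaction terms involving them factorize, while the old pairs interact through $\chi(x)^2\chi(y)^2V(x-y)$. The true energy change therefore differs from the change in $\mathcal E$ only by
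\[
\Big\langle\sum_{i,j}M(x_i,y_j)\Big\rangle-\iint M\rho_\up\rho_\dn,\qquad
M(x,y)=[1-\chi(x)^2\chi(y)^2]V(x-y),
\]
evaluated in the piece of Step 1. The function $R^3M(x,\cdot)$ is $R$-smooth. By Lemma 3, $\sum_jM(x,y_j)$ differs from its mean by $O(R^{-8/3})$, uniformly in $x$. This term is thus $O(R^{-8/3}N_{\mathcal Z})$, like the error in Step 1.

\step{Step 6: The errors of Lemma 2.}
All four potentials are $R$-smooth where needed, by the density bounds. The regular balls contribute $O(L^3\ell^{-2}|\Gamma|)$. The balls within $O(\ell)$ of the surface $d=3L/4$ contribute $O(R^{-5/3}\ell L^2|\Gamma|)$. Since $L\asymp JR^{3/2}$, both are negligible.

The dilate of any remaining ball contains a point $x$, well inside $\Omega$, with $|U_i(x)-2/3|>R^{-1/10}$. We claim that
\begin{equation}
\int_{|y-x|\le2R}(f+\tilde f)\gtrsim R^{23/10}.
\label{rough}
\end{equation}
For $U_1$, the bound $|\nabla U_1|\lesssim1/R$ gives $|u_\up-n_0|\gtrsim R^{-1/10}$ on a ball of radius $\asymp R^{9/10}$. There $f\gtrsim R^{-2/5}$ by Lemma 1(i). For $U_2=V*u_\up$, Jensen's inequality gives $w_R*|u_\up-n_0|^4(x)\gtrsim R^{-2/5}$, and Lemma 1(i) applies again. The case $U_3=V*\tilde v_\dn$ is the same with $\tilde f$. Finally, (\ref{weyl}) with $s=0$ gives $U_4=V*S(U_3)+O(1/R)$. So $|U_3-2/3|\gtrsim R^{-1/10}$ somewhere within $R$ of $x$, and the previous argument applies.

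By (\ref{rough}) and bounded overlap, these balls contribute at most $R^{-1/2}\int_\Omega(f+\tilde f)$. By (a) and (\ref{gain}), this is $o(F_*)$ plus a negligible term. Adding all the steps, we find that the energy of each piece, less its IMS error, exceeds $E_0$ by at least
\[
(1-o(1))(N_*+F_*)-\big(C\zeta/J+o(1)\big)R^{5/2}|\Gamma| .
\]

Now use (b). A cell of $\Gamma$ outside the frame either lies within $3\xi$ of a dense point or still has $F_Q\ge(\zeta-o(1))R^{5/2}$. A dense point contributes at least $DR^3/2$ to $N_*$, and any point is within $3\xi$ of at most eight cells. Thus $N_*+F_*\ge\frac19\zeta R^{5/2}|\Gamma\setminus{\rm frame}|$. Taking $J$ large proves (\ref{peierls}). $\Box$

\smallskip
Steps 1--3, with the estimates for $U_1$ and $U_2$ in Step 6, also apply when $\Gamma$ is all of $\Lambda$. They then use neither (a), (b) nor Lemma 1(ii), and give $E_0/|\Lambda|\ge\min\Phi-o(R^{-2})$. Plane wave determinants give the opposite bound. Consequently, for all $\mu_\sigma=5/3+O(1/R)$,
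\begin{equation}
p(\mu_\up,\mu_\dn)=-\min\Phi+o(R^{-2}).
\label{pressure}
\end{equation}

\head{Long-range order:}
Let $\Psi$ be a ground state of $K$ with definite particle numbers. Define
\[
\vartheta_Q=\frac\pi2\Big[1-\eta\Big(\frac{F_Q}{\zeta R^{5/2}}\Big)\eta\Big(\frac{D_Q}{D}\Big)\Big],
\qquad \eta(x)=\min\{1,[2-x]_+\},
\]
except on the frame, where $\vartheta_Q=\pi/2$. Draw a configuration from $|\Psi|^2$. Then label the cells independently, \emph{bad} with probability $\sin^2\vartheta_Q$ and \emph{good} otherwise. The connected clusters of bad cells are contours. The probability that $\Gamma$ is a cluster is $\langle A_\Gamma^2\rangle$, where
\[
A_\Gamma=\prod_{Q\in\Gamma}\sin\vartheta_Q\prod_{Q\in{\rm collar}}\cos\vartheta_Q .
\]
The Proposition applies to $A_\Gamma\Psi$. On the other hand, the eigenvalue equation gives the identity familiar from Agmon estimates,
\[
\langle A_\Gamma\Psi,(K-E_0)A_\Gamma\Psi\rangle=\langle|\nabla A_\Gamma|^2\rangle .
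\]

The angle $\vartheta_Q$ varies only where $D_Q\le2D$. There $|\nabla D_Q|^2\lesssim R^{-5}$. Also $|\nabla F_Q|^2\lesssim L^3R^{-2}$, because each of $O(L^3)$ particles contributes a gradient $\lesssim\int|\nabla V|\lesssim1/R$. So $|\nabla\vartheta_Q|\le1$ for large $R$.

Each particle affects at most eight angles. Up to a sign, differentiating in $\vartheta_Q$ interchanges sine and cosine, which reverses the label of $Q$. Hence
\begin{equation}
\big(|\Gamma|-2|\Gamma\cap{\rm frame}|\big)\Pr(\Gamma\text{ is a cluster})
\le\frac{160}{\zeta R^{5/2}}\sum_{Q\in\Gamma\cup{\rm collar}}
\Pr(\Gamma\text{ is a cluster after reversing }Q).
\label{flip}
\end{equation}

Fix an integer $\nu$. Let $\mathcal C_Q$ be the cluster containing $Q$, empty if $Q$ is good. Let $\mathcal M$ be the expectation of $\min(|\mathcal C_Q|,\nu)^2$, averaged over cells. Multiply (\ref{flip}) by $\min(|\Gamma|,\nu)^2$ and sum over $\Gamma$.

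After $Q$ is reversed, at most 27 clusters contain or touch it. Each has size at most $1+\sum_{Q'}|\mathcal C_{Q'}|$, where $Q'$ runs over $Q$ and its neighbors. The Cauchy-Schwarz inequality then gives
\[
\mathcal M\le\frac{C}{\zeta R^{5/2}}(1+\mathcal M)+2\nu^2\times(\text{fraction of cells in the frame}).
\]
The last term vanishes in the thermodynamic limit. So for large $R$,
\begin{equation}
\limsup_{|\Lambda|\to\infty}\mathcal M\le R^{-2}\qquad\text{for every }\nu .
\label{moment}
\end{equation}

A cluster of $k<\nu$ cells encloses at most $k^3$ cells. By (\ref{moment}), the expected fraction of cells that are bad, or enclosed by such a cluster, is at most $2R^{-2}$. Now divide $\Lambda$ into cubic blocks $\mathcal B$, each with a fixed but arbitrarily large number of cells. The expected fraction of blocks meeting a cluster of size $\ge\nu$ vanishes as $\nu\to\infty$.

In any other block, all good cells that are not enclosed have the same sign. Indeed, join two of them by a path in the block. The sign is constant along good stretches by Lemma 4. When the path meets a cluster, the cells just before its first entry and just after its last exit lie in the exterior collar. That collar is connected and good, so their signs agree.

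To convert signs into densities, write $N_\dn(\mathcal B)=n_0|\mathcal B|(1+\kappa_0+Y_{\mathcal B})$, and define $Y_Q$ in the same way. In a good cell $V*\rho_\dn$ is bounded. Since $S$ is monotone with nonzero slope near $2/3$,
\[
|V*\rho_\dn-gn_0(1+\kappa_0-s_Qm_0)|\lesssim|\alpha-s_Qm_0| .
\]
Integrate this over $Q$, and use (\ref{sign}) and $\int_QV*\rho_\dn=gN_\dn(Q)+O(RL^2)$. The result is $|Y_Q+s_Qm_0|\lesssim m_0/J$.

For bad cells, note that $E_0\le0$ bounds the kinetic energy density. Neumann bracketing and the Pauli principle then bound the average of $(N_\dn(Q)/L^3)^{5/3}$. By H\"older's inequality, bad cells contribute $O(R^{-4/5})=o(m_0)$ to the average of $|Y_Q|$. Averaging over blocks in the thermodynamic limit, we obtain
\begin{equation}
\overline{\langle|Y_{\mathcal B}|\rangle}\ge m_*\equiv m_0\,\big(1-C/J-o(1)\big),
\label{lro}
\end{equation}
uniformly in the block size.

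We finish with an argument of Griffiths' type~\cite{griffiths}. Impose Neumann conditions on the blocks and drop the repulsion between them. For $h>0$ and either sign, each block obeys
\[
K_{\mathcal B}\ge\pm hN_\dn(\mathcal B)-|\mathcal B|\,p(\mu,\mu\pm h)-o(|\mathcal B|).
\]
In each particle number sector choose the sign of $Y_{\mathcal B}$. Take the expectation in $\Psi$, and let first the volume and then the block size tend to infinity. This gives
\[
\max_\pm\big[p(\mu,\mu\pm h)-p(\mu,\mu)\mp hn_0(1+\kappa_0)\big]\ge hn_0m_* .
\]
Letting $h\to0$ at fixed $R$ shows that
\begin{equation}
\mathcal D(\mu)\text{ contains a point with }|n_\dn/n_0-1-\kappa_0|\ge m_* .
\label{kink}
\end{equation}

\head{Polarization:}
It remains to pass to a prescribed density. Put $\mu_{\up,\dn}=5/3+t/R\pm sR^{-3/2}$, where $t$ may now have either sign. By (\ref{landau}) and (\ref{pressure}), the convex function $R^2p/(2n_0)-Rt$ converges, after a constant is subtracted, to
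\[
\max_{\kappa,m}\,[t\kappa+sm-G(\kappa,m)].
\]
The convergence is locally uniform in $(t,s)$, so limits of subgradients are subgradients of the limit. At $s=0$, every point $n_0(1+\kappa+m,1+\kappa-m)$ of $\mathcal D(\mu)$ therefore obeys
\begin{equation}
R\kappa=\tfrac65[t]_+-\tfrac34[-t]_++o(1),\qquad Rm^2\le\tfrac{27}5[t]_++o(1).
\label{sub}
\end{equation}

The prescribed density has $\kappa=k_F^3-1=O(1/R)$. Choose $\mu$ with $(n/2,n/2)\in\mathcal D(\mu)$. Then $P$ is the largest $m/(1+\kappa)$ in $\mathcal D(\mu)$ at this $\kappa$. The total density is monotone in $\mu$, so (\ref{sub}) forces $t$ to be bounded. It also gives $P^2\le\frac92[\kappa]_++o(1/R)$.

For the reverse inequality we may assume that $R\kappa$, and hence $t$, stays above a positive constant. By (\ref{kink}), (\ref{sub}) and symmetry, $\mathcal D(\mu')$ contains a point with $m\ge m_*-O(1/R)$ for every $\mu'$ near $\mu$. Let $\mu'$ tend to $\mu$ from below and from above. This gives two such points in $\mathcal D(\mu)$, with total densities at most $n$ and at least $n$. A convex combination of them has total density exactly $n$.

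Since $m_0^2=\frac92\kappa+o(1/R)$ and $J$ can be arbitrarily large, we conclude that $P^2=\frac92[\kappa]_++o(1/R)$. This is (\ref{goal}), and the Theorem is proved. $\Box$

\head{Comparison with simulations and experiments:}
The origin of the shift in (\ref{main}) is simple. For a long-range potential the Fermi sea responds to the Born length $b$, while two particles in vacuum avoid each other and so have $a<b$. The content of the Theorem is that many-body correlations neither cancel this shift nor destroy the weak order it produces.

For a slightly rounded version of the square barrier of Ref.~\cite{crt}, $I$ is close to $6/5$. The leading term of (\ref{main}) then vanishes at $k_Fa\simeq\pi/2-2.96/(k_FR)$. Its dependence on $I$ is an exact instance of the non-universality noted in Refs.~\cite{crt,pilati}.

The result has limits. We have not computed how large $k_FR$ must be, and the Theorem does not confirm the hard sphere value $k_Fa\simeq0.9$. Below the shifted threshold we prove $P=o((k_FR)^{-1/2})$, rather than $P=0$. A weak first order transition~\cite{duine,bkv} is therefore allowed, but any jump of $P$ in this window is $o((k_FR)^{-1/2})$. Finally, the experiments~\cite{jo,sanner,valtolina} probe the metastable upper branch, to which a ground state argument does not apply.

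\head{Conclusions:}
A three-dimensional Fermi gas with a smooth, sufficiently long but finite-range repulsion between unlike spins is ferromagnetic before $k_Fa$ reaches $\pi/2$. At the Stoner value itself, its polarization already satisfies $P^2\simeq27\pi I/(4k_FR)$. For these potentials, the early onset suggested by QMC is a property of the exact ground state.

\end{document}
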